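# Hotelling's T²-test is minimax, and its Gaussian mixture martingale is growth-optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1963, Giri, Kiefer and Stein proved that Hotelling's $T^2$-test maximizes worst-case power among all tests when there are three bivariate observations. The general case resists the Hunt–Stein theorem because the general linear group is not amenable. The same obstacle blocks the optimality theory of the multivariate anytime-valid t-test. We prove that the $T^2$-test is exactly minimax in every dimension $p$, for every sample size $n>p$, every level, and every pair of null and alternative effect sizes. We prove the same for the $R^2$-test of multiple correlation. The least favorable priors are weighted hitting distributions of a Markov chain on the parameter space, along which the discounted likelihood is a martingale. The construction also gives three results on test martingales. The multivariate form of the Gaussian mixture t-test martingale has optimal worst-case e-power, averaged over its prior on the effect size, among all e-values at every $n>p$. The likelihood ratio of $T^2$ for a fixed effect size is never optimal when $p\ge2$. For $n\ge p+2$, however, it loses at most one nat.

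## 1 Introduction

The t-test owes much of its optimality to scale invariance. At a fixed sample size, the Hunt–Stein theorem shows that discarding the scale of the data costs no worst-case power. In the sequential setting, the scale invariant likelihood ratio underlies the confidence sequence of Lai (1976) and the closed-form test martingale studied by Wang and Ramdas (2025). Pérez-Ortiz et al. (2024) show that this reduction costs no worst-case e-power either. Both optimality theorems require the group to be *amenable*.

Wang and Ramdas close their paper by proposing the multivariate problem, in which the t-test becomes the $T^2$-test of Hotelling (1931). Valid sequential procedures exist here (Jackson and Bradley, 1961; Hall et al., 1965), and Lindon (2026) has recently worked out the Gaussian mixture martingale and its confidence sequence. Their optimality is harder, since the group $\mathrm{GL}(p)$ is not amenable for $p\ge2$. Invariance under this group can have a real cost: the best equivariant covariance estimator is not minimax (James and Stein, 1961). Pérez-Ortiz et al. (2024, Section 5.1) single out Hotelling's problem in asking whether amenability is needed.

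The fixed-sample question is much older. The $T^2$-test is admissible (Stein, 1956) and proper Bayes (Kiefer and Schwartz, 1965). It is locally and asymptotically minimax (Giri and Kiefer, 1964a), and approximately minimax for large $n$ (Linnik, 1966; Linnik et al., 1967). Giri, Kiefer and Stein (1963) reduced *exact* minimaxity to the existence of a nonnegative solution of an integral equation, which they found for $p=2$, $n=3$. Linnik et al. (1966) treated $p=2$, $n=4$, and Shalaevskii (1969a) treated $p=2$ with general $n$. The parallel work on the $R^2$-test is due to Giri and Kiefer (1964b) and Shalaevskii (1969b).

We know of no published proof for $p\ge3$ in either problem, and Tsai (2017) describes the minimaxity of $T^2$ as unsettled. One qualification is needed. We have relied on secondary accounts of Shalaevskii's work, and we recall his short announcement (Shalaevskii, 1968) being cited for general $p$ with the null $\mu=0$. We have not been able to consult it.

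Our contributions are the following.

1. We prove that the $T^2$-test is minimax and most stringent for all $n>p$ and all levels. The null may be $\mu=0$ or any upper bound on the Mahalanobis effect size (Theorem 4.1).

2. We prove the same for the $R^2$-test, where the null may be any upper bound on the multiple correlation (also Theorem 4.1).

3. We show that the Gaussian mixture Hotelling martingale is exactly growth-optimal among all e-values, invariant or not, at all times $n>p$ simultaneously (Theorem 5.2).

4. We show that for $p\ge2$ the likelihood ratio of $T^2$ against a fixed effect size is never growth-optimal (Theorem 5.3). Amenability therefore cannot be dropped from the theorem of Pérez-Ortiz et al. For $n\ge p+2$, the loss of this ratio, and of its mixtures, is at most one nat (Theorem 5.4).

We do not solve the integral equation explicitly. Instead we show that multiplying its kernel by an exponential of the test statistic amounts to moving the *parameter* at random, in such a way that the effect size cannot jump upward. We run this motion until the effect size reaches the desired value. Optional stopping shows that the discounted law of the endpoint solves the equation, and this solution is nonnegative by construction.

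## 2 Preliminaries

### 2.1 Notations

Throughout, $n>p\ge1$. For $y\in\mathbb R_+^p=[0,\infty)^p$ we write $|y|=\sum_i y_i$, and we let $\Delta(\delta)=\{y\in\mathbb R^p_+:|y|=\delta\}$. The Euclidean norm is $\|\cdot\|$. With $(a)_k$ the rising factorial, Kummer's function is
$$
\Phi(a,b;x)=\sum_{k\ge0}\frac{(a)_k}{(b)_k}\frac{x^k}{k!}.
$$
A *test* is a $[0,1]$-valued statistic. An *e-value* is a nonnegative statistic with expectation at most 1 under every null distribution.

### 2.2 Two Testing Problems

In both problems $X$ is the $n\times p$ matrix with rows $X_i^\top$. The test statistic $R$ is the squared length of the projection of a unit vector $e\in\mathbb R^n$ onto the column space of $X$.

**Problem T.** The $X_i$ are i.i.d. $N(\mu,\Sigma)$, with $\mu\in\mathbb R^p$ and $\Sigma\succ0$ unknown. Put
$$\theta=\mu^\top\Sigma^{-1}\mu,\qquad \delta=n\theta/2,\qquad e=(1,\dots,1)^\top/\sqrt n.$$
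With $S_n=\sum_iX_i$ and $V_n=\sum_iX_iX_i^\top$, we have $R=R_n=S_n^\top V_n^{-1}S_n/n$. Hotelling's statistic is $T^2=(n-1)R/(1-R)$.

**Problem R.** The pairs $(Z_i,X_i)\in\mathbb R\times\mathbb R^p$ are i.i.d. centered normal with unknown nonsingular covariance. Let $\delta\in[0,1)$ be the squared population multiple correlation of $Z_i$ on $X_i$. Put $e=Z/\|Z\|$, where $Z=(Z_1,\dots,Z_n)^\top$. Then $R$ is the statistic usually called $R^2$.

We call the set of model distributions with a given $\delta$ a *shell*, and denote it by $\mathcal N_\delta$. The following facts are classical (Anderson, 2003, Chapters 4 and 5). In both problems the law of $R$ is continuous, depends only on $\delta$, and is stochastically increasing in $\delta$. At $\delta=0$ it is $\mathrm{Beta}(\frac p2,\frac{n-p}2)$. In Problem T, the likelihood ratio of $R$ against $\delta=0$ is
$$
\ell_\delta(R)=\mathrm e^{-\delta}\,\Phi\big(\tfrac n2,\tfrac p2;\delta R\big). \tag{1}
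$$

### 2.3 The Triangular Reduction

This subsection recalls the reduction used by Giri, Kiefer and Stein (1963) and Giri and Kiefer (1964b). For completeness, both lemmas are proved in Appendix A.1.

Gram–Schmidt orthogonalization gives $X=UL^\top$ almost surely. Here $U$ has orthonormal columns $u_1,\dots,u_p$, and $L$ belongs to the group $\mathsf G$ of lower triangular matrices with positive diagonal. The map $X_i\mapsto gX_i$, for $g\in\mathsf G$, sends $(L,U)$ to $(gL,U)$.

In Problem R we enlarge $\mathsf G$ by positive rescalings of $Z$, append $\|Z\|$ to $L$, and append $e$ to $U$. In both problems $\mathsf G$ preserves every shell. For a law $Q$ of the sample, $gQ$ denotes its image under $g$.

The group $\mathsf G$ is solvable, hence amenable. Thus there are probability measures $\Pi_k$ on $\mathsf G$ such that, for each $g$, the total variation distance between $\Pi_k$ and its right translate by $g$ tends to zero (Reiter's condition; see Bondar and Milnes, 1981). For a bounded statistic $f=f(L,U)$, put $f_k(U)=\int f(g,U)\,\Pi_k(\mathrm dg)$.

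**Lemma 2.1 (Hunt–Stein averaging).** *For every law $Q$ of the sample,*
$$
\inf_{g}\mathrm E_{gQ}f\le\liminf_k\mathrm E_Qf_k\le\limsup_k\mathrm E_Qf_k\le\sup_g\mathrm E_{gQ}f .
$$

Let $r_i=(e^\top u_i)^2$, so that $|r|=R$. Under all of $\mathcal N_0$, the statistic $U$ has the same law $P$, and $(r,1-R)$ is $\mathrm{Dirichlet}(\frac12,\dots,\frac12,\frac{n-p}2)$. For $y,t\in\mathbb R_+^p$ define
$$
K(y,t)=\prod_{i=1}^p\exp\{y_i(t_1+\dots+t_{i-1})\}\;\Phi\big(a_i,\tfrac12;y_it_i\big),\qquad a_i=\frac{n-i+1}2\ge1. \tag{2}
$$
Note that $K(0,t)=1$, and that $K(wy,t)=K(y,wt)$ for $w>0$. Define also
$$\widetilde K(y,t)=\mathbb E\,K(y,Wt),\qquad W\sim\mathrm{Gamma}(n/2,1).$$

**Lemma 2.2 (Triangular likelihood ratios).** *Let $y\in\mathbb R^p_+$, with $|y|<1$ in Problem R. There is a mixture $Q_y$ of $2^p$ members of $\mathcal N_{|y|}$, depending measurably on $y$, under which the $P$-density of $U$ is*
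$$
\mathrm e^{-|y|}K(y,r)\quad\text{in Problem T},\qquad (1-|y|)^{n/2}\widetilde K(y,r)\quad\text{in Problem R}.
$$
*The function $\widetilde K$ is finite and continuous on $\{|y|<1,\ |t|\le1\}$. In Problem T, every member of $\mathcal N_\delta$ gives $r$ the same law as some $Q_y$ with $y\in\Delta(\delta)$.*

Comparing with (1), we obtain
$$
\mathrm E_P\big[\mathrm e^{-|y|}K(y,r)\,\big|\,R\big]=\ell_{|y|}(R). \tag{3}
$$

### 2.4 Hotelling Martingales and Their e-Power

Consider Problem T with the null $\mu=0$. Let $\pi$ be a prior on $\theta\in[0,\infty)$ with finite mean. The mixture
$$
M_n^\pi=\int\ell_{n\theta/2}(R_n)\,\pi(\mathrm d\theta),\qquad n>p,
$$
is a test martingale on the filtration generated by the $\mathrm{GL}(p)$-invariant statistics (Hall et al., 1965). A point mass $\pi$ gives the statistic of Jackson and Bradley (1961). Taking $\pi=\pi_c$, the law of $\chi_p^2/c^2$, and integrating (1) term by term gives
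$$
G_n^{(c)}=\Big(\frac{c^2}{n+c^2}\Big)^{p/2}\Big(1-\frac{S_n^\top V_n^{-1}S_n}{n+c^2}\Big)^{-n/2}. \tag{4}
$$
For $p=1$ this is the scale invariant t-test martingale of Wang and Ramdas (2025). For general $p$, see Lindon (2026).

**Definition 2.3 (Worst-case e-power).** For an e-value $E=E(X_1,\dots,X_n)$ for $\mu=0$, let
$$
\mathcal W_\pi(E)=\int\ \inf_{Q\in\mathcal N_{n\theta/2}}\mathrm E_Q[\log E]\ \pi(\mathrm d\theta).
$$
Let $\mathcal W^*_{\pi,n}$ be the supremum of $\mathcal W_\pi(E)$ over all such e-values.

The infimum runs over both the covariance and the direction of the mean. It is universally measurable in $\theta$ and at most $n\theta/2$, so the integral is well defined. For a point mass, $\mathcal W_\pi$ is the GROW criterion of Grünwald et al. (2024). The time-$n$ value of any e-process computed from the data, in any filtration, competes in $\mathcal W^*_{\pi,n}$.

## 3 Least Favorable Priors via Optional Stopping

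The triangular reduction turns a shell into a simplex of alternatives $Q_y$. Consider Problem T with the null $\delta=0$. The test $\mathbf 1\{R>C\}$ is a Neyman–Pearson test against a mixture of these alternatives if
$$
\int_{\Delta(\delta)}K(y,r)\,\lambda(\mathrm dy)=1\qquad\text{for all } r\in\Delta(C) \tag{5}
$$
for some *nonnegative* measure $\lambda$. This is the Giri–Kiefer–Stein equation.

### 3.1 A Positive Product Formula

We start with a single factor of $K$.

**Lemma 3.1 (Scalar product formula).** *Let $a\ge1$. For $y,s\ge0$ there is a random variable $Y\in[0,y+s]$ such that*
$$
\mathrm e^{st}\,\Phi(a,\tfrac12;yt)=\mathbb E\,\Phi(a,\tfrac12;Yt)\qquad\text{for all }t\ge0 .
$$
*It can be taken to be a jointly measurable function of $(y,s)$ and auxiliary randomness.*

Informally, $Y$ is the position at time $s$ of a particle that starts at $y$, rises at unit speed, and occasionally drops to a random fraction of its height. Such self-similar processes and their hypergeometric eigenfunctions are known (Carmona et al., 1998; Patie, 2009). Appendix A.2 gives a direct proof that includes the endpoint $a=1$.

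The key observation is that the cross terms in (2) allow these scalar motions to be chained. The amount $y+s-Y$ lost by one coordinate becomes the running time of the preceding coordinates.

**Theorem 3.2 (Product formula for the triangular kernel).** *For $y\in\mathbb R_+^p$ and $s\ge0$ there is a random vector $Y=Y(y,s)\in\mathbb R_+^p$, jointly measurable in the same sense, such that*
$$
|Y|\le|y|+s\qquad\text{and}\qquad \mathrm e^{s|t|}K(y,t)=\mathbb E\,K(Y,t)\quad\text{for all }t\in\mathbb R_+^p . \tag{6}
$$

*Proof.* Let $K_j$ be the product of the first $j$ factors in (2), a function of the first $j$ coordinates of $y$ and $t$. We prove the claim for $K_j$ by induction. The case $j=1$ is Lemma 3.1.

For $j\ge2$, put $\sigma=t_1+\dots+t_{j-1}$. Draw $Y_j$ from Lemma 3.1 with inputs $(a_j,y_j,s)$, and let $s'=y_j+s-Y_j\ge0$. Then
$$
\begin{aligned}
\mathrm e^{s(\sigma+t_j)}K_j(y,t)
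&=K_{j-1}(y,t)\,\mathrm e^{(y_j+s)\sigma}\;\mathbb E\,\Phi(a_j,\tfrac12;Y_jt_j)\\
&=\mathbb E\Big[\mathrm e^{s'\sigma}K_{j-1}(y,t)\cdot \mathrm e^{Y_j\sigma}\Phi(a_j,\tfrac12;Y_jt_j)\Big].
\end{aligned}
$$
Given $Y_j$, draw $(Y_1,\dots,Y_{j-1})$ from the induction hypothesis with running time $s'$. The last expression becomes $\mathbb E K_j(Y,t)$. Moreover,
$$\sum_{i\le j}Y_i\le\sum_{i<j}y_i+s'+Y_j=\sum_{i\le j}y_i+s. \qquad\square$$

At $y=0$, formula (6) writes $\mathrm e^{sR}$ as a mixture of likelihood ratios, in the spirit of Kiefer and Schwartz (1965). That mixture is spread over many shells. Having the formula at *every* $y$ lets us iterate it and stop on a single shell.

### 3.2 Stopping on a Shell

Fix a step size $\varepsilon>0$. Define a Markov chain in $\mathbb R_+^p$ by $Y^{(0)}=0$ and $Y^{(k+1)}=Y(Y^{(k)},\varepsilon)$, using fresh randomness at each step. By (6),
$$
\mathrm e^{-k\varepsilon|t|}K(Y^{(k)},t),\qquad k\ge0, \tag{7}
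$$
is a martingale with initial value 1 for every $t$. Also, $|Y^{(k)}|$ increases by at most $\varepsilon$ per step.

Stop when $|Y^{(k)}|$ first reaches $\delta$. The discount factor in (7) is the same for all $t\in\Delta(C)$, so optional stopping gives (5) as $\varepsilon\to0$. Two refinements give the following theorem, proved in Appendix A.2. A nonzero null is handled by stopping at two levels. Problem R is handled by mixing the martingales (7) and stopping at a linear boundary.

**Theorem 3.3 (Least favorable priors).** *Let $K_*=K$ in Problem T and $K_*=\widetilde K$ in Problem R. Let $C\in(0,1)$ and $0\le\delta_0<\delta_1$, with $\delta_1<1$ in Problem R. There are finite nonnegative measures $\lambda_j$ on $\Delta(\delta_j)$, $j=0,1$, such that $F_j(r)=\int K_*(y,r)\,\lambda_j(\mathrm dy)$ satisfy*
$$
F_1\le F_0\ \text{ if }|r|\le C,\qquad F_1=F_0=1\ \text{ if }|r|=C,\qquad F_1\ge F_0\ \text{ if }C\le|r|\le1 .
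$$

## 4 Minimaxity of the T²- and R²-Tests

**Theorem 4.1 (Minimaxity).** *Consider Problem T or Problem R with any $n>p\ge1$. Let $\alpha\in(0,1)$ and $0\le\delta_0<\delta_1$, with $\delta_1<1$ in Problem R. Let $\psi^*=\mathbf 1\{R>C\}$ have rejection probability $\alpha$ on $\mathcal N_{\delta_0}$, and let $\beta(\delta_1)$ be its power on $\mathcal N_{\delta_1}$. Then every test $\psi$ satisfies*
$$
\sup_{Q\in\mathcal N_{\delta_0}}\mathrm E_Q\psi\le\alpha\quad\Longrightarrow\quad\inf_{Q\in\mathcal N_{\delta_1}}\mathrm E_Q\psi\le\beta(\delta_1).
$$
*Consequently, among all level-$\alpha$ tests of $\delta\le\delta_0$, the test $\psi^*$ maximizes the minimum power over $\delta=\delta_1$, and over $\delta\ge\delta_1$.*

*Proof.* Take $\lambda_0,\lambda_1$ from Theorem 3.3. They are nonzero because $F_j=1$ on $\Delta(C)$. Let $Q^j$ be the mixture of the $Q_y$ over the normalized $\lambda_j$. By Lemma 2.2, the $P$-density of $U$ under $Q^j$ is $F_j(r)/b_j$ for some constant $b_j>0$.

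The averages $\psi_k$ of Lemma 2.1 take values in $[0,1]$, so $(\psi^*-\psi_k)(F_1-F_0)\ge0$ pointwise. Integrating under $P$ gives
$$
b_1\big(\beta(\delta_1)-\mathrm E_{Q^1}\psi_k\big)\ \ge\ b_0\big(\alpha-\mathrm E_{Q^0}\psi_k\big).
$$
Each $gQ^j$ is a mixture of members of $\mathcal N_{\delta_j}$. Lemma 2.1 therefore gives $\limsup_k\mathrm E_{Q^0}\psi_k\le\alpha$, and then
$$
\inf_{Q\in\mathcal N_{\delta_1}}\mathrm E_Q\psi\le\liminf_k\mathrm E_{Q^1}\psi_k\le\beta(\delta_1).
$$
The last claim follows because the power of $\psi^*$ increases with $\delta$. $\square$

The *envelope power* at $Q$ is the supremum of the power at $Q$ over level-$\alpha$ tests. A test is *most stringent* if it minimizes the largest shortfall from the envelope over the alternative.

**Corollary 4.2 (Stringency).** *The test $\psi^*$ is most stringent for $\delta\le\delta_0$ against $\delta>\delta_0$.*

*Proof.* The group $\mathrm{GL}(p)$, together with rescalings of $Z$ in Problem R, preserves the null and acts transitively on each shell. The envelope is therefore constant on shells. By Theorem 4.1, $\psi^*$ minimizes the largest shortfall on every shell separately. $\square$

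**Remark 4.3 (Nuisance means).** The theorem also covers the two-sample $T^2$-test, a single contrast in a multivariate linear model, and the $R^2$-test with unknown means. After an orthogonal change of rows, the data are those of Problem T or R, plus independent rows with unrestricted means. Adjoining translations of those rows to $\mathsf G$ keeps the group solvable and leaves $U$ unchanged, so the same proof applies.

**Remark 4.4 (Sequential tests and confidence sequences).** Take $\delta_0=0$ in Problem T. For any level-$\alpha$ sequential test, rejection by time $n$ is a level-$\alpha$ test. So is exclusion of $0$ at time $n$ by any $(1-\alpha)$-confidence sequence. Hence $\beta(n\theta/2)$ is the exact upper bound on the worst-case probability of either event at effect size $\theta$. Wang and Ramdas (2025) observe that a non-invariant interval can beat the t-interval on a given sample when $\alpha$ is small. In no dimension can such gains improve the worst-case false coverage over a shell.

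## 5 Optimality of Sequential Hotelling Tests

We now work in Problem T with the null $\mu=0$. The results of this section are proved in Appendix A.3. For a measure $\nu$ on $\mathbb R^p_+$, put
$$
m_\nu(r)=\int\mathrm e^{-|y|}K(y,r)\,\nu(\mathrm dy).
$$
The following bound is a variant of the main theorem of Pérez-Ortiz et al. (2024) for the amenable group $\mathsf G$.

**Lemma 5.1 (Upper bound on e-power).** *If $\nu$ is a probability measure under which $2|y|/n\sim\pi$, then $\mathcal W^*_{\pi,n}\le\mathrm E_P[m_\nu\log m_\nu]$.*

The law of $R$ is constant on shells, so $\mathcal W_\pi(M_n^\pi)=\mathrm E_P[M_n^\pi\log M_n^\pi]$. Thus $M_n^\pi$ is optimal whenever it equals $m_\nu$ for such a $\nu$. For the Gaussian mixture, the product formula supplies one at each $n$.

**Theorem 5.2 (Exact optimality of the Gaussian mixture).** *For all $p\ge1$, $c>0$ and $n>p$,*
$$
\mathcal W_{\pi_c}\big(G_n^{(c)}\big)=\mathcal W^*_{\pi_c,n}.
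$$

One might expect Theorem 4.1 to give the same conclusion for a point mass. Indeed, Pérez-Ortiz et al. (2024, Section 5.1) point to the classical priors for $p=2$ as a route to it. However, those priors reproduce the likelihood ratio of $R$ only on the level set $\{R=C\}$, and they vary with $C$. No single prior serves all level sets.

**Theorem 5.3 (The invariant likelihood ratio is not GROW).** *Let $n>p\ge2$ and $\delta>0$. There is an e-value $E$ for $\mu=0$ such that*
$$
\inf_{Q\in\mathcal N_\delta}\mathrm E_Q\big[\log E-\log\ell_\delta(R_n)\big]>0 .
$$

So in the same model, $\mathrm{GL}(p)$-invariance costs no worst-case power at any level, yet it does cost worst-case e-power. The cost is uniformly bounded.

**Theorem 5.4 (Invariance costs at most one nat).** *For all $p\ge2$, all $n\ge p+2$, and every prior $\pi$ with finite mean,*
$$
0\le\mathcal W^*_{\pi,n}-\mathcal W_\pi(M_n^\pi)\le1 .
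$$

This bounds the total loss in expected log-evidence at time $n$. It does not grow with $n$, $p$ or the effect size.

## 6 Comparison of Results

The table sets our results beside the earlier ones, subject to the qualification in Section 1.

| Property | $p=1$ | Earlier work, $p\ge2$ | This paper, $p\ge2$ |
|---|---|---|---|
| $T^2$-test minimax | Yes (Hunt–Stein) | Exact for $p=2$; local, asymptotic or approximate for general $p$ | Exact for all $n>p$ and $\delta_0\ge0$ |
| $R^2$-test minimax | Yes (Hunt–Stein) | Exact for $p=2$; local for general $p$ | Exact for all $n>p$ and $\delta_0\ge0$ |
| $G_n^{(c)}$ optimal among all e-values | Yes (Pérez-Ortiz et al.) | Validity and asymptotic growth (Lindon) | Yes, for all $n>p$ |
| $\ell_\delta(R_n)$ is GROW | Yes (Pérez-Ortiz et al.) | Outside the amenable theory | Never; loss at most 1 for $n\ge p+2$ |

## 7 Concluding Remarks

Martingales, mixtures and optional stopping are normally applied to a stream of data. Here we applied them to a stream of parameters, with the data held fixed, and obtained least favorable priors for two classical non-amenable problems.

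Several questions remain. The constant in Theorem 5.4 is probably not sharp, and we have not identified the optimal e-value in Theorem 5.3. Our e-power results concern deterministic times, and the priors that certify them change with $n$, so they do not give exact optimality of expected rejection times. Finally, our argument uses the fact that the rejection boundary is a level set of $|r|$. Multivariate analysis of variance with several contrasts will need a further idea.

## A Omitted Proofs

### A.1 Proofs for the Triangular Reduction

**Proof of Lemma 2.1.** By Fubini's theorem,
$$
\int\mathrm E_{gQ}f\;\Pi_k(\mathrm dg)-\mathrm E_Qf_k=\mathrm E_Q\int\{f(gL,U)-f(g,U)\}\,\Pi_k(\mathrm dg).
$$
The inner integral on the right is bounded, and tends to zero for every $(L,U)$ by Reiter's condition. Dominated convergence completes the proof. $\square$

**Proof of Lemma 2.2.** In Problem T, take $\Sigma=I$ and $\sqrt n\,\mu_i=m_i=\pm\sqrt{2y_i}$, with independent uniform signs. Given the signs, the columns of $X$ are independent $N(m_ie,I_n)$.

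Condition also on the first $i-1$ columns. Then $u_i$ is the direction of a normal vector with identity covariance in the orthogonal complement of $u_1,\dots,u_{i-1}$, which has dimension $2a_i$. Its mean is the projection of $m_ie$, with squared length $2y_i(1-\sum_{j<i}r_j)$. Relative to the uniform distribution, $u_i$ therefore has density
$$
\exp\Big\{-y_i\Big(1-\sum_{j<i}r_j\Big)\Big\}\;\mathbb E\exp\{\chi\,m_i\,e^\top u_i\},\qquad\chi^2\sim\chi^2_{2a_i}.
$$
We have $\mathbb E\chi^{2k}=2^k(a_i)_k$ and $(2k)!=4^kk!\,(\frac12)_k$. Averaging the last factor over the sign of $m_i$ thus gives $\Phi(a_i,\frac12;y_ir_i)$. The product over $i$ is $\mathrm e^{-|y|}K(y,r)$.

Any member of $\mathcal N_\delta$ is carried by $\mathsf G$ to one with $\Sigma=I$, and changing the signs of columns leaves $r$ unchanged. This proves the last assertion of the lemma.

In Problem R, take $Z\sim N(0,I_n)$. Let $X$ equal $Z\xi^\top$ plus an independent standard normal matrix, where $\xi_i=\pm\sqrt{y_i/(1-|y|)}$ with independent uniform signs. The squared multiple correlation is $\|\xi\|^2/(1+\|\xi\|^2)=|y|$.

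The variable $W=\|Z\|^2/2$ is $\mathrm{Gamma}(n/2,1)$ and independent of $e$. Given $Z$, the preceding calculation applies with $y$ replaced by $Wy/(1-|y|)$. The density is therefore
$$
\frac1{\Gamma(n/2)}\int_0^\infty w^{n/2-1}\mathrm e^{-w/(1-|y|)}K\Big(\frac{wy}{1-|y|},r\Big)\mathrm dw=(1-|y|)^{n/2}\widetilde K(y,r).
$$

Finally, Kummer's transformation gives, for $x\ge0$,
$$\Phi(a_i,\tfrac12;x)\le\Phi(n+\tfrac12,\tfrac12;x)=\mathrm e^x\,\Phi(-n,\tfrac12;-x),$$
and the last factor is a polynomial of degree $n$. Hence $K(y,t)\le\text{const}\cdot(1+|y||t|)^{np}\mathrm e^{|y||t|}$. Finiteness and continuity of $\widetilde K$ follow by dominated convergence. $\square$

### A.2 Proofs for Least Favorable Priors

**Proof of Lemma 3.1.** Write $f(x)=\Phi(a,\frac12;x)=\sum_kc_kx^k$ and $b=a-\frac12>0$. We use three independent random variables:

- $B\sim\mathrm{Beta}(\frac12,b)$;
- $H\sim\mathrm{Beta}(a-1,1)$, with $H=0$ if $a=1$;
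- $J\ge1$, with $\mathbb P(J>x)=x^{-b}$ for $x\ge1$.

*Step 1: two identities.* Since $\mathbb EB^k=(\frac12)_k/(a)_k$,
$$
\mathbb Ef(Bx)=\mathrm e^x. \tag{8}
$$
For $k\ge1$ we have $\mathbb EH^k=(a-1)/(a-1+k)$, and so
$$
c_k\big(k-b+b\,\mathbb EH^k\big)=c_k\,\frac{k(k-\frac12)}{a-1+k}=c_{k-1}.
$$
Thus $xf'(x)-bf(x)+b\,\mathbb Ef(Hx)=xf(x)$. It follows that, for $x>0$,
$$
\frac{\mathrm d}{\mathrm dx}\big\{x^{-b}\mathrm e^{-tx}f(tx)\big\}=-b\,x^{-b-1}\mathrm e^{-tx}\,\mathbb Ef(tHx).
$$
For $y>0$, integrate from $y$ to $y+s$ and multiply by $y^b\mathrm e^{t(y+s)}$. This gives
$$
\mathrm e^{st}f(ty)=\Big(\frac y{y+s}\Big)^bf\big(t(y+s)\big)+\int_y^{y+s}\frac{b\,y^b}{x^{b+1}}\,\mathrm e^{t(y+s-x)}\,\mathbb Ef(tHx)\,\mathrm dx. \tag{9}
$$

*Step 2: iteration.* Start a Markov chain at $(y_0,s_0)=(y,s)$. With independent copies $(J_k,H_k)$ of $(J,H)$, set
$$
(y_{k+1},s_{k+1})=\begin{cases}(y_k+s_k,\ 0)&\text{if }y_kJ_k\ge y_k+s_k,\\ (H_ky_kJ_k,\ y_k+s_k-y_kJ_k)&\text{otherwise.}\end{cases}
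$$
The chain does not depend on $t$, and states with a zero coordinate are fixed. By (9), $\mathrm e^{s_kt}f(ty_k)$ is a martingale.

Both $s_k$ and $y_k+s_k$ are nonnegative and nonincreasing. Hence the martingale is bounded, and $(y_k,s_k)$ converges to some $(y_\infty,s_\infty)$ with $y_\infty+s_\infty\le y+s$. Moreover,
$$
s_k-s_{k+1}=\min\{s_k,\ y_k(J_k-1)\}\to0,
$$
while almost surely $J_k\ge2$ infinitely often. Therefore $\min\{s_\infty,y_\infty\}=0$ almost surely.

*Step 3: conclusion.* Put $Y=y_\infty+s_\infty B$, with $B$ independent of the chain. Then $0\le Y\le y+s$. One of $y_\infty$ and $s_\infty$ vanishes, so (8) and bounded convergence give
$$
\mathbb Ef(tY)=\mathbb E\big[\mathrm e^{s_\infty t}f(ty_\infty)\big]=\mathrm e^{st}f(ty).
$$
As a pointwise limit of measurable functions, $Y$ is jointly measurable in $(y,s)$ and the auxiliary variables. $\square$

**Proof of Theorem 3.3.** Use the chain $Y^{(k)}$ of Section 3.2, taking $\varepsilon<1-\delta_1$ in Problem R. Let $\omega$ be the point mass at 1 in Problem T, and the $\mathrm{Gamma}(n/2,1)$ law in Problem R. For $r\in\mathbb R_+^p$ with $|r|\le1$, define
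$$
N_k(r)=\int\mathrm e^{-k\varepsilon Cw}K(Y^{(k)},wr)\,\omega(\mathrm dw)\in[0,\infty].
$$
Then $N_0(r)=1$. By (6) and Tonelli's theorem,
$$
\mathbb E\big[N_{k+1}(r)\mid Y^{(0)},\dots,Y^{(k)}\big]=\int\mathrm e^{\varepsilon(|r|-C)w}\,\mathrm e^{-k\varepsilon Cw}K(Y^{(k)},wr)\,\omega(\mathrm dw). \tag{10}
$$
This is at least $N_k(r)$ if $|r|\ge C$, and at most $N_k(r)$ if $|r|\le C$.

We can write $N_k(r)=D_kK_*(\widehat Y^{(k)},r)$, where
$$
(D_k,\widehat Y^{(k)})=\begin{cases}\big(\mathrm e^{-k\varepsilon C},\ Y^{(k)}\big)&\text{in Problem T},\\[2pt] \big((1+k\varepsilon C)^{-n/2},\ Y^{(k)}/(1+k\varepsilon C)\big)&\text{in Problem R}.\end{cases}
$$
The second line follows by rescaling $w$. In both cases $D_k\downarrow0$ and $|\widehat Y^{(k+1)}|\le|\widehat Y^{(k)}|+\varepsilon$.

Let $\tau_j=\inf\{k\ge0:|\widehat Y^{(k)}|\ge\delta_j\}$. These stopping times do not depend on $r$, and $\tau_0\le\tau_1$. For $k\le\tau_1$ we have $|\widehat Y^{(k)}|\le\delta_1+\varepsilon$, and so $N_k(r)\le\text{const}\cdot D_k$. The process stopped at $\tau_1$ is thus bounded, and it tends to zero on $\{\tau_1=\infty\}$. By (10), it is a submartingale if $|r|\ge C$ and a supermartingale if $|r|\le C$.

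Define measures of mass at most one by
$$
\lambda_j^\varepsilon(A)=\mathbb E\big[D_{\tau_j};\ \tau_j<\infty,\ \widehat Y^{(\tau_j)}\in A\big].
$$
They are supported on $\{\delta_j\le|y|\le\delta_j+\varepsilon\}$, and
$$
\int K_*(y,r)\,\lambda_j^\varepsilon(\mathrm dy)=\mathbb E\big[N_{\tau_j}(r);\ \tau_j<\infty\big].
$$
By optional stopping for bounded sub- and supermartingales, these two integrals satisfy all the relations claimed for $F_0$ and $F_1$.

Choose a sequence $\varepsilon\downarrow0$ along which both measures converge weakly. The limits $\lambda_j$ are supported on $\Delta(\delta_j)$. For each $r$, the function $K_*(\cdot,r)$ is continuous on a compact set containing all the supports. The relations therefore pass to the limit. $\square$

### A.3 Proofs for Sequential Hotelling Tests

**Proof of Lemma 5.1.** Let $E$ be an e-value. For $\kappa>1$, put $E^\kappa=(E\wedge\kappa)\vee\kappa^{-1}$. Its expectation under any null distribution is at most $1+1/\kappa$.

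We first show that truncation has little effect, uniformly on each shell. For $Q\in\mathcal N_\delta$, let $\Lambda$ be its likelihood ratio against the null distribution with the same covariance. Under $Q$ we have $\log\Lambda\sim N(\delta,2\delta)$ and $\mathrm E_Q[E/\Lambda]\le1$. Also,
$$
\log E-\log E^\kappa\le\log_+(E/\kappa)\le\log_+(\Lambda/\sqrt\kappa)+E/(\Lambda\sqrt\kappa).
$$
Hence $\mathrm E_Q\log E\le\mathrm E_Q\log E^\kappa+\eta_\kappa(\delta)$, where
$$
\eta_\kappa(\delta)=\mathbb E\big(N(\delta,2\delta)-\tfrac12\log\kappa\big)_++\kappa^{-1/2}\le\delta+\sqrt{2\delta}+1 .
$$
By dominated convergence, $\bar\eta_\kappa=\int\eta_\kappa(n\theta/2)\,\pi(\mathrm d\theta)$ tends to zero as $\kappa\to\infty$.

Now let $\bar Q=\int Q_y\,\nu(\mathrm dy)$. Every $g\bar Q$ is a mixture of model distributions with $\theta\sim\pi$. Therefore
$$
\mathcal W_\pi(E)\le\inf_g\mathrm E_{g\bar Q}\log E^\kappa+\bar\eta_\kappa .
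$$
The $P$-density of $U$ under $\bar Q$ is $m_\nu$. Two applications of Jensen's inequality give
$$
\mathrm E_{\bar Q}\big[(\log E^\kappa)_k\big]\le\mathrm E_{\bar Q}\big[\log (E^\kappa)_k\big]\le\mathrm E_P[m_\nu\log m_\nu]+\log\mathrm E_P\big[(E^\kappa)_k\big].
$$
Apply Lemma 2.1 to $\log E^\kappa$ under $\bar Q$, and to $E^\kappa$ under a null distribution. We obtain
$$
\mathcal W_\pi(E)\le\mathrm E_P[m_\nu\log m_\nu]+\log(1+1/\kappa)+\bar\eta_\kappa .
$$
Let $\kappa\to\infty$. $\square$

**Proof of Theorem 5.2.** Let $q=n/(n+c^2)$ and $W\sim\mathrm{Gamma}(n/2,1)$. Given $W$, draw $Y=Y(0,qW)$ from Theorem 3.2. For $|r|\le1$,
$$
\mathbb EK(Y,r)=\mathbb E\,\mathrm e^{qW|r|}=(1-q|r|)^{-n/2}.
$$
Put $\nu(\mathrm dy)=(1-q)^{p/2}\,\mathrm e^{|y|}\,\mathbb P(Y\in\mathrm dy)$. By (4), $m_\nu=G_n^{(c)}$. Integrating this identity under $P$ shows that $\nu$ has mass one.

Conditioning on $R$ and using (3) gives
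$$
\int\ell_{|y|}(x)\,\nu(\mathrm dy)=\int\ell_{n\theta/2}(x)\,\pi_c(\mathrm d\theta)
$$
for almost every $x\in(0,1)$. Both sides are power series in $x$, so their coefficients agree. That is, the laws of $|y|$ under $\nu$ and of $n\theta/2$ under $\pi_c$ have the same moments after weighting by $\delta\mapsto\mathrm e^{-\delta}$. The second weighted law is a multiple of a gamma law, which is determined by its moments. Hence $2|y|/n\sim\pi_c$.

Lemma 5.1 now gives
$$\mathcal W^*_{\pi_c,n}\le\mathrm E_P\big[G_n^{(c)}\log G_n^{(c)}\big]=\mathcal W_{\pi_c}\big(G_n^{(c)}\big).$$
The reverse inequality holds because $G_n^{(c)}$ is an e-value. $\square$

**Proof of Theorem 5.3.** *Step 1: no probability measure $\nu$ on $\Delta(\delta)$ has $m_\nu=\ell_\delta(R)$ almost surely.*

Suppose one does. Both sides are entire functions of $r$, and $r$ has a positive density on an open set. After rescaling, we obtain a random $y\in\Delta(1)$ with
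$$
\mathbb EK(y,t)=\Phi\big(\tfrac n2,\tfrac p2;|t|\big)=1+\frac np|t|+\frac\gamma2|t|^2+\cdots,\qquad\gamma=\frac{n(n+2)}{p(p+2)}.
$$
As a function of $t$, the kernel $K$ is a product of functions of the individual $t_j$. The coefficient of $t_j$ is
$$A_j=(n-j+1)y_j+\sum_{i>j}y_i,$$
and $\sum_jA_j=n|y|=n$. For $j<p$, the coefficient of $t_jt_p$ is $A_jA_p$. With $k=n-p+1$, the coefficient of $t_p^2$ is $\frac{k+2}{6k}A_p^2$. Matching coefficients gives
$$
\mathbb EA_p=\frac np,\qquad\mathbb E[A_jA_p]=\gamma\quad(j<p),\qquad\mathbb EA_p^2=\frac{3k}{k+2}\,\gamma .
$$
Multiply $\sum_jA_j=n$ by $A_p$ and take expectations:
$$
\frac{n^2}p=\gamma\Big(p+2-\frac6{n-p+3}\Big).
$$
This simplifies to $(p+2)(n-p+3)=3(n+2)$, that is, $(p-1)(n-p)=0$. This contradicts $n>p\ge2$.

*Step 2: an improving direction.* Write $\ell=\ell_\delta(R)$. Let $\mathcal M$ be the set of all $m_\nu$ with $\nu$ a probability measure on $\Delta(\delta)$. It is convex. It is also compact in $L^2(P)$, being a continuous image of a weakly compact set of measures. By Step 1, $\ell\notin\mathcal M$.

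Let $m^*$ be the point of $\mathcal M$ nearest to $\ell$. Put $h_0=m^*-\ell$ and $v=\mathrm E_Ph_0^2>0$. The projection inequality gives $\mathrm E_P[h_0(m-\ell)]\ge v$ for all $m\in\mathcal M$. So $h=h_0-\mathrm E_P[\ell h_0]$ is a bounded function of $r$ with
$$
\mathrm E_P[\ell h]=0,\qquad\mathrm E_P[mh]\ge v\quad\text{for all }m\in\mathcal M .
$$
If $0<\varepsilon\|h\|_\infty\le\frac12$, then $E=\ell\,(1+\varepsilon h)$ is an e-value. By Lemma 2.2, the $P$-density of $r$ under any $Q\in\mathcal N_\delta$ belongs to $\mathcal M$. Since $\log(1+x)\ge x-x^2$ for $|x|\le\frac12$,
$$
\mathrm E_Q[\log E-\log\ell]\ge\varepsilon v-\varepsilon^2\|h\|_\infty^2 .
$$
The right side does not depend on $Q$, and it is positive for small $\varepsilon$. $\square$

**Proof of Theorem 5.4.** Only the upper bound needs proof.

*Step 1: a joint hitting law.* We claim that there is a probability law $\Gamma$ of a pair $(\tau,Y)\in[0,\infty)\times\Delta(1)$ such that
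$$
\mathrm E_\Gamma\big[\mathrm e^{-\tau|t|}K(Y,t)\big]=1\qquad\text{for all }t\in\mathbb R_+^p . \tag{11}
$$
Let $\varepsilon\le1$, and stop the martingale (7) at $\tau_1=\inf\{k:|Y^{(k)}|\ge1\}$. For $t\ne0$, the stopped martingale is bounded and tends to zero on $\{\tau_1=\infty\}$. So (11) holds for the sub-probability law of $(\varepsilon\tau_1,Y^{(\tau_1)})$ on $\{\tau_1<\infty\}$.

Take a weak limit along some sequence $\varepsilon\downarrow0$, in the compact space $[0,\infty]\times\{1\le|y|\le2\}$. The limit is supported on $\{|y|=1\}$. For $t\ne0$ the integrand extends continuously by zero to $\tau=\infty$, so the identity persists. Letting $t\to0$ shows that the limit gives mass one to $\{\tau<\infty\}$. This proves the claim.

Fix $\delta>0$. Put $t=\delta r$ in (11) and condition on $R$ under $P$. By (3) and continuity,
$$
\mathrm e^{\delta}\,\ell_\delta(x)\,\mathrm E_\Gamma\,\mathrm e^{-\delta\tau x}=1\qquad\text{for all }x\in(0,1). \tag{12}
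$$

*Step 2: the prior for a typical critical value.* Let $\bar x$ be the mean of $R$ on $\mathcal N_\delta$. Consider two densities for $(\tau,Y,r)$ with respect to $\Gamma\otimes P$:
$$
q_1=\ell_\delta(\bar x)\,\mathrm e^{-\delta\tau\bar x}K(\delta Y,r),\qquad q_0=\mathrm e^{-\delta\tau|r|}K(\delta Y,r).
$$
By (11), $q_0$ is a probability density under which $r$ has its null law.

By (12), $q_1$ is also a probability density. Under it, $(\tau,Y)$ has the law $\Gamma$ tilted by $\mathrm e^{-\delta\tau\bar x}$, so $\tau$ is integrable. Given $(\tau,Y)$, the vector $r$ has its law under $Q_{\delta Y}$, so $R$ has conditional mean $\bar x$.

Let $\nu_\delta$ be the law of $\delta Y$ under $q_1$, and write $m_\delta=m_{\nu_\delta}$. This is the $P$-density of $r$ under $q_1$. Kullback–Leibler divergence decreases under marginalization, so
$$
\mathrm E_P[m_\delta\log m_\delta]\le\mathrm E_{q_1}\log\frac{q_1}{q_0}=\log\ell_\delta(\bar x)+\delta\,\mathrm E_{q_1}[\tau(R-\bar x)]=\log\ell_\delta(\bar x).
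$$
Write $\mathrm E_\delta$ for expectation under the law of $R$ on $\mathcal N_\delta$. By (3), we conclude that
$$
\mathrm E_P\Big[m_\delta\log\frac{m_\delta}{\ell_\delta(R)}\Big]\le\log\ell_\delta(\bar x)-\mathrm E_\delta\log\ell_\delta(R). \tag{13}
$$

*Step 3: the right side of (13) is at most 1.* For $a\ge b>0$, the logarithmic derivative of $\Phi(a,b;x)$ is the mean of $(a+k)/(b+k)$ under weights proportional to $(a)_kx^k/((b)_kk!)$. The ratio is nonincreasing in $k$, and the weights increase stochastically with $x$. Hence $\ell_\delta$ is log-concave.

The $\mathrm{Beta}(\frac p2,\frac{n-p}2)$ density $w$ is also log-concave, because $p\ge2$ and $n-p\ge2$. The Lebesgue density $h=w\ell_\delta$ of $R$ is therefore log-concave, and it is absolutely continuous on $[0,1]$. By Jensen's inequality, $\log w(\bar x)\ge\mathrm E_\delta\log w(R)$. So the right side of (13) is at most
$$
\begin{aligned}
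\mathrm E_\delta[\log h(\bar x)-\log h(R)]&\le\mathrm E_\delta\Big[\frac{h'(R)}{h(R)}(\bar x-R)\Big]=\int_0^1h'(x)(\bar x-x)\,\mathrm dx\\
&=1-(1-\bar x)h(1)-\bar x\,h(0)\le1 .
\end{aligned}
$$

*Step 4: mixing over shells.* Let $\nu_0$ be the point mass at $0$. The explicit tilt in Step 2 shows that $\nu_\delta$ depends measurably on $\delta$. Put $\nu=\int\nu_{n\theta/2}\,\pi(\mathrm d\theta)$, so that $2|y|/n\sim\pi$ under $\nu$.

By joint convexity of the Kullback–Leibler divergence and Steps 2 and 3,
$$\mathrm E_P\big[m_\nu\log(m_\nu/M_n^\pi)\big]\le1.$$
By (3), $\mathrm E_P[m_\nu\mid R]=M_n^\pi$. Lemma 5.1 now yields
$$
\mathcal W^*_{\pi,n}\le\mathrm E_P[m_\nu\log m_\nu]\le1+\mathrm E_P[M_n^\pi\log M_n^\pi]=1+\mathcal W_\pi(M_n^\pi).\qquad\square
$$
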